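# 3d mirror symmetry of elliptic stable envelopes for Hilbert schemes and all cyclic quiver varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove 3d mirror symmetry of elliptic stable envelopes for all Nakajima varieties of affine type A. In particular, the Hilbert scheme of points in the plane is self-dual, and the moduli space of rank r instantons is dual to the ℤ/r-equivariant Hilbert scheme.

## 1. Introduction

Rimányi, Tarasov and Varchenko [RTV] constructed elliptic stable envelopes for cotangent bundles of partial flag varieties. Aganagic and Okounkov [AO] constructed them for all Nakajima varieties. These classes depend on equivariant parameters $a$, Kähler parameters $z$, and the symplectic weight $\hbar=e^{2\eta}$. For a variety with finitely many fixed points, put
$$S_{fg}=\frac{\operatorname{Stab}(f)|_g}{\operatorname{Stab}(g)|_g}.$$
The *3d mirror symmetry* conjecture of Aganagic and Okounkov (see [RSVZ1]) predicts a mirror variety and a bijection $f\mapsto f^!$ of fixed points such that
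$$S_{fg}(a,z,\eta)=\pm\,S_{g^!f^!}(z,a,-\eta).\tag{1}$$

**Previous results.** Identity (1) is known for cotangent bundles of Grassmannians [RSVZ1] and of full flag varieties [RSVZ2, RW], and for hypertoric varieties [SZ]. The strongest result is that of Botta and Rimányi [BR], for bow varieties of *finite* type A.

In affine type there are explicit formulas for the stable envelopes [S2, D]. Koroteev and Zeitlin [KZ] proved self-duality of the quantum K-theory ring of $\operatorname{Hilb}^d(\mathbb C^2)$. Identity (1) for this variety is Conjecture 1 of [S3]. It is the input from which Kononov and Smirnov [KS] derive the Gorsky–Neguț wall-crossing conjecture. In November 2026 Lyu and Rimányi [LR] proved Goresky–MacPherson duality in affine type A, a degree-two shadow of (1), and stated (1) as a conjecture. Both [S3] and [LR] refer to further work on the problem by others, which I have not seen.

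**New results.**

**Theorem A.** *Identity (1) holds for every Nakajima variety of a cyclic quiver, including the Jordan quiver, with the standard stability condition and arbitrary dimension vector, framing and chamber. The mirror is again such a variety. The number of vertices and the total framing rank are exchanged.*

Theorem 2.1 specifies the mirror, the bijection and the sign. The basic case is the conjecture of [S3], written in our normalization.

**Theorem B.** *Let the torus act on $\mathbb C^2$ with weights $\eta-u$ and $\eta+u$. Let $\zeta-\eta$ be the Kähler parameter of $\operatorname{Hilb}^d(\mathbb C^2)$ for the standard polarization. In the chamber $u<0$, for all partitions $\lambda,\mu$ of $d$,*
$$S_{\lambda\mu}(u,\zeta,\eta)=S_{\mu^t\lambda^t}(\zeta,u,-\eta).$$

We do not treat vertex functions, or affine bow varieties that are not quiver varieties.

**Method.** Fixed points are periodic 0/1 arrays. Rows carry equivariant parameters, columns carry Kähler parameters, and the mirror map transposes the array. The general theory describes what happens when two rows are exchanged. We must prove the corresponding statements for columns.

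To do so we insert an extra row, the *probe*, with a new parameter $x$, and move it across the array. This conjugates any discrepancy by an explicit diagonal matrix depending on $x$. At the start and at the end the discrepancy does not depend on $x$, and this forces it to vanish.

The use of exchange relations follows [RTV, RSVZ2, RW]. The probe adapts two ideas of Maulik and Okounkov [MO]: vacuum matrix elements of R-matrices are operators of multiplication by tautological classes, and affine R-matrices factor into those of type $A_\infty$ (see also [S1]). The arrays come from I. Frenkel's level-rank duality and appear for bow varieties in work of Nakajima and of Gyenge–Rimányi (see [LR]). We use no earlier case of (1).

## 2. The statement

### 2.1. Arrays

A *row* is a sequence of 0s and 1s indexed by $j\in\mathbb Z$, equal to 1 for $j\ll0$ and to 0 for $j\gg0$. Its 1s occupy the positions $c+\lambda_r-r+1$, $r\ge1$, for a unique *charge* $c\in\mathbb Z$ and partition $\lambda$. The row is a *vacuum* if $\lambda=\varnothing$. The box $(r,s)$ of $\lambda$ has *content* $c+s-r$. Adding a box of content $\ell$ moves a 1 from position $\ell$ to $\ell+1$.

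We use two kinds of arrays.

* A *finite array* is an $m\times n$ matrix of 0s and 1s. Its rows are extended by 1s on the left and 0s on the right.
* A *periodic array* of type $(m,n)$, where $m,n\ge1$, is a family of rows $(f_{ij})_{j}$, $i\in\mathbb Z$, with $f_{i+m,j+n}=f_{ij}$.

The index $i$ increases downwards. *Row gap* $i$ lies between rows $i$ and $i+1$, and column gaps are numbered likewise. In the periodic case, every exchange or insertion of rows or columns is applied to all translates at once.

Let $c_i$ be the charge of row $i$, let $v_{i\ell}$ be its number of boxes of content $\ell$, and put $v_\ell=\sum_i v_{i\ell}$. A *class* $K$ is the finite set of arrays with given $(c_i)$ and $(v_\ell)$. Put
$$H_{fg}(i,j)=\sum_{i'\le i,\ j'>j}(g_{i'j'}-f_{i'j'}).$$
When the charges agree, this equals $\sum_{i'\le i}(v_{i'j}(g)-v_{i'j}(f))$. So two finite arrays lie in one class exactly when they have the same row and column sums. Two periodic arrays do so exactly when $H_{fg}$ has finite support modulo the period.

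Order each class by $g\le f\iff H_{fg}\ge0$. For fixed $f$, the set of $g$ such that $H_{fg}$ vanishes at prescribed places is convex in this order. Restriction to a convex subset respects products and inverses of triangular matrices.

The *mirror* of $f$ is the array $f^!_{ji}=1-f_{ij}$. Within a class, $H_{fg}(i,j)$ is also the sum of $g-f$ over $i'>i$, $j'\le j$. Hence $H_{g^!f^!}(j,i)=H_{fg}(i,j)$. So the mirror map sends $K$ onto a class $K^!$ and reverses the order.

Let $\operatorname{inv}(f)$ count the pairs consisting of a 1 and a 0 strictly southwest of it. Let $|H_{fg}|$ be the sum of the values of $H_{fg}$. Both are taken modulo the period. Define
$$\varepsilon(f,g)=(-1)^{|H_{fg}|-\operatorname{inv}(g)+\operatorname{inv}(f)} .$$
Then $\varepsilon(f,g)\varepsilon(g,h)=\varepsilon(f,h)$.

### 2.2. Varieties

Attach a parameter $a_i$ to row $i$ and a parameter $z_j$ to column $j$. In the periodic case $a_{i+m}=a_i+\alpha$ and $z_{j+n}=z_j+\beta$, where $\alpha,\beta$ are further independent variables. Rows and columns carry their parameters with them when they are moved. We write characters as sums of formal exponentials and set $q=e^\eta$.

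Let $X=X_K$ be the Nakajima variety with dimensions $v_\ell$ and framings $W_\ell=\sum_{c_i=\ell}e^{a_i}$. The quiver is $A_{n-1}$ in the finite case and the $n$-cycle in the periodic case. Stability means that $W$ generates $V$. The variety is connected [CB].

The character $q$ scales all arrows. In the periodic case $e^{\pm\alpha}$ scales the two arrows of one edge, which we record by the rule $V_{\ell+n}=e^\alpha V_\ell$ for the tautological bundles. Put $(LV)_\ell=V_{\ell+1}+V_{\ell-1}-(q+q^{-1})V_\ell$. Then
$$TX=q\sum_{\ell}\big[(LV+W)_\ell V_\ell^*+V_\ell W_\ell^*\big],\tag{2}$$
summed over the vertices of the quiver.

The fixed points of the torus $\mathsf A=\{\eta=0\}$ are the elements of $K$. A box $(r,s)$ of content $\ell$ in row $i$ contributes the weight $a_i-(r+s-1)\eta$ to $V_\ell$. We use the chamber containing the cone $\{a_i<a_{i+1}\text{ for all }i\}$.

Every cyclic quiver variety with every chamber arises in this way. Each framing line gives one translation orbit of rows, and a generic cocharacter with $\alpha>0$ orders all these rows. If $\alpha<0$, first reverse the orientation of the cycle.

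### 2.3. Stable envelopes

Let $\vartheta$ be the odd Jacobi theta function, written additively. For $N=\sum n_we^w$ put
$$\vartheta(N)=\prod\vartheta(w)^{n_w},\qquad c_1(N)=\sum n_ww,\qquad Q(N)=\sum n_ww^2 .$$
As in [RTV, §6], we describe line bundles by quadratic forms, so that $\vartheta(N)$ has form $Q(N)$. Consider the following form in the Chern roots of the $V_\ell$ and the parameters:
$$\tfrac12Q(TX)+2\mathbf z,\qquad \mathbf z=\sum_\ell (z_\ell-z_{\ell+1})\,c_1(V_\ell).\tag{3}$$
Let $T^{1/2}$ be the standard polarization given by an orientation of the quiver. Up to terms free of Chern roots, (3) equals $Q(T^{1/2})+2(\mathbf z-\eta c_1(T^{1/2}))$. So (3) defines the line bundle of [AO] with Kähler class $\mathbf z-\eta c_1(T^{1/2})$.

We use the following results ([AO, §§3–4]; see also [O]). Here $N^-$ denotes the repelling part of a normal bundle.

* **Existence and uniqueness.** There is a unique section $\operatorname{Stab}(f)$ of (3), twisted by a line bundle from the parameter space, that is supported on the full attracting set of $f$ and restricts to $\vartheta(N_f^-)$ at $f$. Its poles lie on a divisor in the variables $(z,\eta)$ alone, and a generic translate in an ample direction avoids this divisor.
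* **Triangle lemma.** Let $\xi$ be a cocharacter in the closure of the chamber. Then $\operatorname{Stab}=\operatorname{Stab}_\xi\circ\operatorname{Stab}^{X^\xi}$. The map $\operatorname{Stab}_\xi$ depends only on $\xi$. Its diagonal part on a component $F\subset X^\xi$ is multiplication by $\vartheta(N_F^-)$. The Kähler class of $F$ is shifted so that the line bundles match.

Below, Kähler parameters are specialized only to subspaces containing an ample direction. Equivariant parameters are specialized only so that no tangent weight vanishes. All these specializations of $S$ are therefore defined.

Put
$$\widetilde S_{fg}(a,z,\eta)=\varepsilon(f,g)\,S_{g^!f^!}(z,a,-\eta).$$

**Theorem 2.1.** *For every periodic class, $S=\widetilde S$.*

## 3. Rows and columns

### 3.1. Tangent weights

Let $V_G,W_G$ be the parts of $V,W$ belonging to a set $G$ of rows, and put
$$N_{GG'}=q\sum_{\ell\in\mathbb Z}\big[(LV_G+W_G)_\ell V_{G',\ell}^*+V_{G,\ell}W_{G',\ell}^*\big].\tag{4}$$
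Then $N_{G'G}=q^2N_{GG'}^*$. By (2), $T_fX=\sum N_{ii'}(f)$, summed over pairs of rows modulo the period. The terms with $i<i'$ form $N_f^-$.

For two rows $i,i'$, call column $j$ *up* if $(f_{ij},f_{i'j})=(1,0)$, *down* if this pair is $(0,1)$, and *constant* otherwise. Put
$$u_{ii'}(j)=a_i-a_{i'}+\eta\Big(\sum_{j'\le j}-\sum_{j'>j}\Big)(f_{ij'}-f_{i'j'}).$$

**Lemma 3.1.** *We have*
$$N_{ii'}(f)=\sum_{j\ \mathrm{up}}e^{u_{ii'}(j)}-e^{a_i-a_{i'}}\,\frac{q^{|c_i-c_{i'}|}-q^{c_{i'}-c_i}}{1-q^{-2}} .$$
*Its rank is the smaller of the numbers of up and down columns.*

*Proof.* Let $\pi_i(\ell)=\#\{j\le\ell:f_{ij}=0\}+\#\{j>\ell:f_{ij}=1\}$. Summing along a diagonal of the partition gives
$$V_{i,\ell}=e^{a_i}\frac{q^{-|\ell-c_i|}-q^{-\pi_i(\ell)}}{q-q^{-1}},\qquad (LV_i+W_i)_\ell=e^{a_i}(f_{i\ell}-f_{i,\ell+1})\,q^{-\pi_i(\ell)} .$$
Substitute in (4). The operator $L$ is symmetric and $Lq^{|\ell-c|}=(q-q^{-1})\delta_{\ell c}$. With $y=\pi_{i'}-\pi_i$ we get
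$$N_{ii'}=\frac{e^{a_i-a_{i'}}}{1-q^{-2}}\Big[\sum_\ell(f_{i\ell}-f_{i,\ell+1})q^{y(\ell)}-q^{|c_i-c_{i'}|}\Big].$$
Summation by parts turns the sum into $q^{c_{i'}-c_i}+(1-q^{-2})\sum_{j\text{ up}}q^{y(j)}$. Finally, $u_{ii'}=a_i-a_{i'}+\eta y$ and $\#\text{up}-\#\text{down}=c_i-c_{i'}$. ∎

### 3.2. Row properties

Suppose $m\ge2$ and fix a row gap $i$. Two arrays $f,g\in K$ lie in the same *row block* if $H_{fg}$ is supported on this gap and its translates. Keeping only rows $i,i+1$, and a sufficiently wide window of columns, identifies a row block with a finite two-row class. Its *induced parameters* are $a_i,a_{i+1}$ and
$$z_j+\eta\big(\#\{i'<i:f_{i'j}=1\}+\#\{i'>i+1:f_{i'j}=0\}\big).\tag{5}$$
They are constant on the block.

A bar denotes the effect of exchanging rows $i$ and $i+1$. This changes the chamber but not the variety, and we identify the two classes. Let $D$ be the diagonal matrix
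$$D(f)=\prod_{j\text{ up}}\Big(-\frac{\vartheta(u_{i,i+1}(j-1))}{\vartheta(u_{i,i+1}(j))}\Big).$$
By Lemma 3.1, $D$ equals $\vartheta(N_{i+1,i})/\vartheta(N_{i,i+1})$ up to a scalar depending only on the charges and parameters.

**Proposition 3.2.** *The matrices $S$ have the following properties.*

**(R0)** *$S_{ff}=1$, and $S_{fg}=0$ unless $g\le f$.*

**(R1)** *On a row block, $S$ equals the matrix $S$ of the two-row class with the induced parameters.*

**(R2)** *$R=\bar SDS^{-1}$ is block diagonal for the row blocks.*

**(R3)** *Insert a fixed row $\mathsf p$, with a new parameter $x$, in a fixed gap. This embeds $K$ in a class $K^+$. Suppose $N_{\mathsf p,i}$ vanishes on $K^+$ for all old rows $i$ above (respectively below) $\mathsf p$. Then $S^{K^+}|_K$ equals $S^K$ with each $z_j-z_{j+1}$ increased (respectively decreased) by $\eta\sum_{j'}(\mathsf p_{j'}-\mathsf p_{j'+1})$. Here $j'$ runs over $j$ and its translates. In particular, $S^{K^+}|_K$ does not depend on $x$.*

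*Proof.* Paths from the framing give $\mathsf A$-eigensections that generate $V_\ell$, each of some weight $a_{i'}$. Consider the dimension of the span, at a point of $X$, of those with $i'>i$. It is lower semicontinuous and equals $\sum_{i'>i}v_{i'\ell}(f)$ at $f$.

It has the same value on the whole attracting cell of $f$. Indeed, functions on the cell have nonpositive weights. So in an equivariant trivialization, a section of weight $a_{i'}$ involves only basis vectors of weight at least $a_{i'}$. Hence $H_{fg}\ge0$ whenever the cell of $g$ meets the closure of the cell of $f$. This proves (R0).

Now let $\xi$ lie in the closure of the chamber, and group the rows by the value of $a_i(\xi)$. A component $F$ of $X^\xi$ is the product of the quiver varieties of the groups, taken modulo translation [MO, §2]. In the Chern roots of $F$ we have $TX=TF+N_F^-+q^2(N_F^-)^*$. Up to terms free of Chern roots, (3) therefore equals
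$$Q(N_F^-)+\tfrac12Q(TF)+2\big(\mathbf z-\eta c_1(N_F^-)\big).$$
By the triangle lemma, the restriction of $S$ to the fixed points of $F$ is the matrix $S$ of $F$ with Kähler class $\mathbf z-\eta c_1(N_F^-)$.

The rank of $(LV_G+W_G)_\ell$ is $\mu_{G\ell}=\sum_{i\in G}(f_{i\ell}-f_{i,\ell+1})$. So (4) gives
$$c_1(N_{GG'})=\sum_\ell\big(\mu_{G'\ell}\,c_1(V_{G,\ell})-\mu_{G\ell}\,c_1(V_{G',\ell})\big)+\text{const}.\tag{6}$$

Take $\xi$ generic on the face $a_i=a_{i+1}$. The components $F$ correspond to the row blocks, and (6) gives the shift (5). This proves (R1).

The restriction matrices $S\cdot\operatorname{diag}\vartheta(N_g^-)$ for the two orders of the rows are each a block diagonal matrix times the same matrix of $\operatorname{Stab}_\xi$. Their quotient is block diagonal, which proves (R2).

For (R3), let $\xi$ scale only the new framing line. The hypothesis says that $\xi$ or its inverse lies in the closure of the chamber. The component containing $K$ is the product of $X_K$ with the variety of $\mathsf p$. The stable envelope of a product is the product of the stable envelopes, and (6) gives the shift. ∎

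### 3.3. Signs

**Lemma 3.3.**

1. *$\varepsilon(f^!,g^!)=\varepsilon(f,g)$.*
2. *On a row block, $\varepsilon$ equals the sign of the two-row class. That sign is $(-1)^{\kappa(f)+\kappa(g)}$, where $\kappa$ counts pairs of a down column and an up column to its right.*
3. *Exchanging rows $i,i+1$ multiplies $\varepsilon(f,g)$ by $(-1)^{\mathrm{up}(f)+\mathrm{up}(g)}$, where $\mathrm{up}$ counts the up columns of these rows.*
4. *Inserting a vacuum row of charge $c$ in gap $k$ multiplies $\varepsilon(f,g)$ by $(-1)^{H_{fg}(k,c)}$.*

*Proof.* Part 1 holds because $\operatorname{inv}(f^!)=\operatorname{inv}(f)$.

For a finite array, let $\operatorname{cr}(f)$ count pairs of 1s with one strictly southwest of the other. Then $\operatorname{inv}(f)+\operatorname{cr}(f)=\sum f_{ij}(m-i)(j-1)$. So the exponent of $\varepsilon$ is $\operatorname{cr}(g)-\operatorname{cr}(f)$.

In parts 2 and 3, group rows $i,i+1$ together, and likewise their translates. The contribution to $\operatorname{inv}$ of pairs not lying in one such group depends only on the column sums of the groups and on the other rows. So both parts reduce to computing $\operatorname{cr}$ in a window of the two rows.

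In a two-row class, $\operatorname{cr}\equiv\kappa+\text{const}\pmod2$. This gives part 2. If the two rows contain $r_1$ and $r_2$ ones in the window, then $\operatorname{cr}(f)+\operatorname{cr}(\bar f)=r_1r_2-r_1+\mathrm{up}(f)$. This gives part 3.

In part 4, $|H_{fg}|$ gains $\sum_jH_{fg}(k,j)$, while $\operatorname{inv}(g)-\operatorname{inv}(f)$ gains $\sum_{j>c}H_{fg}(k,j)-\sum_{j<c}H_{fg}(k,j)$. ∎

### 3.4. Column properties

Suppose $n\ge2$ and fix a column gap $j$. *Column blocks* are the mirrors of row blocks. Each is a finite two-column class, with induced parameters $z_j,z_{j+1}$ and
$$a_i-\eta\big(\#\{j'<j:f_{ij'}=0\}+\#\{j'>j+1:f_{ij'}=1\}\big).$$
A prime denotes the effect of exchanging columns $j$ and $j+1$. Again we identify the two classes. Define a diagonal matrix $E$ by
$$\zeta_j(i)=z_j-z_{j+1}+\eta\Big(\sum_{i'\le i}-\sum_{i'>i}\Big)(f_{i'j}-f_{i',j+1}),$$
$$E(f)=\prod_{i:\ (f_{ij},f_{i,j+1})=(0,1)}\frac{\vartheta(\zeta_j(i))}{\vartheta(\zeta_j(i-1))}.$$
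Passing to a row block with the parameters (5) preserves the values of $\zeta_j$ on the retained rows. Passing to a column block likewise preserves those of $u_{ii'}$.

Consider the following properties.

**(C1)** *On a column block, $S$ equals the matrix $S$ of the two-column class with the induced parameters.*

**(C2)** *$U=(S')^{-1}ES$ is block diagonal for the column blocks.*

The mirror substitution turns $(-1)^{\mathrm{up}}D^{-1}$ into $E$. By Lemma 3.3(1–3), the involution $S\mapsto\widetilde S$ therefore exchanges (R1) with (C1) and (R2) with (C2). In particular,
$$\widetilde S\text{ satisfies (R0), (C1) and (C2) for every class.}\tag{7}$$

## 4. The probe

Fix a class $K$ and a column index $c$. The *probe* $\mathsf p^c$ is the following row:

* in the finite case, the row of length $n$ with a single 1, in column $c$;
* in the periodic case, the vacuum row of charge $c$.

Insert it in gap $k$, with parameter $x$. Row exchanges identify the resulting classes, for all $k$, with one finite set $K^+\supset K$. The order on $K^+$ depends on $k$. Let $S^{(k)}$ be the matrix $S$ for position $k$. Let $D^{(k)}$ be the matrix $D$ for *step* $k$, the exchange of the probe with row $k+1$.

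We let $k_-\le k\le k_+$. The *ends* $(k_-,k_+)$ are $(0,m)$ in the finite case, and $(-k_0,k_0)$ with $k_0$ large in the periodic case. Only finitely many $N_{\mathsf p,i}$ are nonzero on $K^+$, so (R3) applies at both ends.

**Lemma 4.1.** *At either end, restriction from $K^+$ to $K$ respects products and inverses of triangular matrices. This remains true if some factors are triangular for the order obtained by a column exchange that fixes $\mathsf p^c$.*

*Proof.* We give a common block triangular form with $K$ as one block. In the finite case, divide $K^+$ according to whether the 1 of the probe row lies left of, in, or right of column $c$.

In the periodic case, fix $\ell$. For $k_0$ large, some row gap separates the translates of the probe that can carry a box of content $\ell$ from the old rows that can. Evaluating $H$ at these gaps shows that the number of boxes in the probe row is monotone on $K^+$. Its zero set $K$ is thus an upper set at $k_-$ and a lower set at $k_+$, for both column orders. ∎

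Say that $f,g\in K$ *agree at $c$* if they have the same column $c$ (finite case), or if $H_{fg}(\cdot,c)=0$ (periodic case). Arrays that agree at every $c$ are equal.

**Lemma 4.2.** *Let matrices $Z^{(k)}$ satisfy*
$$Z^{(k+1)}=D^{(k)}Z^{(k)}(D^{(k)})^{-1}.\tag{8}$$
*Let $f,g\in K$. If $Z_{fg}^{(k_-)}$ and $Z_{fg}^{(k_+)}$ do not depend on $x$, then they vanish unless $f$ and $g$ agree at $c$. The same holds if the left factor in (8) is replaced by $D'^{(k)}$, for a column exchange that fixes $\mathsf p^c$.*

*Proof.* Put $M_g=\sum_iN_{\mathsf p,i}(g)$, summed over the old rows. Then
$$\prod_kD^{(k)}(g)=\gamma\,\frac{\vartheta(q^2M_g^*)}{\vartheta(M_g)},$$
where $\gamma$ depends only on the charges and parameters. Every weight of $M_g$ is $x$ plus an integral combination of the other parameters. For generic values of these, the divisor in $x$ of the fraction determines $(q^{-2}-1)M_g$, and hence $M_g$. So if the entries are nonzero and independent of $x$, then $M_f=M_g$. In the primed version we get $M_{f'}=M_g$.

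In the periodic case $M_g=qe^xV_c^*|_g$ by (4), and this determines every $v_{ic}(g)$. In the finite case the rank of $N_{\mathsf p,i}(g)$ is a constant minus $g_{ic}$, so $M_g$ determines column $c$. A column exchange fixing $\mathsf p^c$ changes neither of these data, nor the charges. ∎

Call a sequence of unitriangular matrices $A^{(k)}$, indexed by a subset of $K^+$, a *sweep* if each $A^{(k+1)}D^{(k)}(A^{(k)})^{-1}$ is block diagonal for the row blocks of step $k$. Rescaling $D^{(k)}$ by a scalar does not affect this notion. By (R2), $S^{(k)}$ is a sweep.

Let a subscript 0 denote the block diagonal part for step $k$. The sweep condition is equivalent to
$$(A_0^{(k+1)})^{-1}A^{(k+1)}=D^{(k)}(A_0^{(k)})^{-1}A^{(k)}(D^{(k)})^{-1}.$$
Each side is a product of matrices triangular for a single order. This gives two facts, valid for any inserted row.

**Lemma 4.3.** *The restriction of a sweep to a subset that is convex for every $k$ is a sweep. If two sweeps $A,B$ have the same block diagonal parts before and after every step, then $Z^{(k)}=(A^{(k)})^{-1}B^{(k)}$ satisfies (8).* ∎

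## 5. The column properties hold for $S$

Put
$$\phi(u,\zeta)=\frac{\vartheta(2\eta)\,\vartheta(u+\zeta)}{\vartheta(u)\,\vartheta(\zeta)} .$$
Call a finite two-row class *thin* if it has at most one up column or at most one down column. All $2\times2$ classes are thin.

**Lemma 5.1.** *For thin classes $S=\widetilde S$. Hence (C1) and (C2) hold for them.*

*Proof.* We may assume the class has more than one element. Suppose first that exactly one of the $r\ge2$ nonconstant columns is up. Number these columns $1,\dots,r$ from the left, with parameters $z_1,\dots,z_r$. Let $k$ denote the array whose up column is the $k$th. Put $u=a_1-a_2$ and $w_k=u+(r+2-2k)\eta$.

By Lemma 3.1, $X$ is a surface whose tangent weights at $k$ are $w_k$ (repelling) and $-w_{k+1}$. It is therefore toric, and the points $k,k+1$ are joined by an invariant curve of weight $w_{k+1}$.

Let $l\le k$. By (3), the terms involving $u$ in the quadratic form of $\operatorname{Stab}(l)|_k$ are those of $(w_k+z_l-z_k)^2$. So
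$$\operatorname{Stab}(l)|_k=C_k\,\vartheta(w_k+z_l-z_k),$$
with $C_k$ independent of $u$ and $C_l=1$. The restrictions to $k$ and $k+1$ coincide on $w_{k+1}=0$. Hence $C_{k+1}\vartheta(z_l-z_{k+1})=C_k\vartheta(z_l-z_k+2\eta)$. For $l<k$ this gives
$$S_{lk}=\phi(w_k,z_l-z_k)\prod_{l<i<k}\frac{\vartheta(z_l-z_i+2\eta)}{\vartheta(z_l-z_i)}.\tag{9}$$

Constant rows of a two-column array do not affect the variety. So the mirror variety is $T^*\mathbb P^{r-1}$. In its own parameters, put $y=c_1(V)+\eta$ and $\omega_k=z_1-z_2+(2k-2-r)\eta$. Its stable envelopes are the familiar weight functions [AO, RTV]
$$\operatorname{Stab}(k^!)=\prod_{i<k}\vartheta(a_i-y+2\eta)\cdot\frac{\vartheta(y-a_k+\omega_k)}{\vartheta(\omega_k)}\cdot\prod_{i>k}\vartheta(y-a_i),$$
where $\omega_k$ is dictated by (3). Restricting to $y=a_l$ gives
$$S_{k^!l^!}=\phi(a_l-a_k,\omega_k)\prod_{l<i<k}\frac{\vartheta(a_i-a_l+2\eta)}{\vartheta(a_l-a_i)}.$$
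The substitution $(a,z,\eta)\mapsto(z,a,-\eta)$ turns this into $(-1)^{k-l}$ times (9). By Lemma 3.3(2), that sign is $\varepsilon(l,k)$.

If exactly one column is down, number the nonconstant columns from the right. The same computation gives (9) with $z_i$ replaced by $-z_i$. The mirror is the cotangent bundle of the dual projective space, which replaces $a_i$ by $-a_i$. So the identity holds again. The last assertion follows from (7). ∎

**Lemma 5.2.** *Fix a class, a row gap $i$ and a column gap $j$. Suppose (C1) and (C2) hold for the two-row classes occurring as row blocks, in all orders of their rows and columns. Then*
$$\bar UD=D'U.\tag{10}$$

*Proof.* By the definitions of $R$ and $U$, (10) is equivalent to
$$\bar ER=R'E.\tag{11}$$

*The $2\times2$ case.* If the class has one element, then $D'=D$ and $\bar E=E$, and (10) is clear. Otherwise list the identity array first. Put $u=a_1-a_2$, $\zeta=z_1-z_2$, $\phi=\phi(u,\zeta)$, $\psi=\phi(-u,\zeta)$, and
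$$\rho(t)=\frac{\vartheta(t-2\eta)\vartheta(t+2\eta)}{\vartheta(t)^2}.$$
By (9),
$$S=\begin{pmatrix}1&\phi\\0&1\end{pmatrix},\quad \bar S=\begin{pmatrix}1&0\\\psi&1\end{pmatrix},\quad S'=\begin{pmatrix}1&0\\-\psi&1\end{pmatrix},\quad \bar S'=\begin{pmatrix}1&-\phi\\0&1\end{pmatrix}.$$
Up to a common scalar, $D=\operatorname{diag}(1,\rho(u))$ and $D'=\operatorname{diag}(\rho(u),1)$. Up to another, $E=\operatorname{diag}(1,\rho(\zeta))$ and $\bar E=\operatorname{diag}(\rho(\zeta),1)$. The three-term theta identity reads $\phi\psi=\rho(u)-\rho(\zeta)$. So, up to the first scalar,
$$R=\begin{pmatrix}1&-\phi\\\psi&\rho(\zeta)\end{pmatrix},\qquad R'=\begin{pmatrix}\rho(\zeta)&-\phi\\\psi&1\end{pmatrix},$$
and (11) follows.

*The two-row case.* By (C2), both sides of (10) are block diagonal for the column blocks. On one block, the columns other than $j,j+1$ contribute the same scalar to $D$ and to $D'$. By (C1), the identity on the block is the $2\times2$ identity.

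*The general case.* By (R2), both sides of (11) are block diagonal for the row blocks. By (R1), $R$ and $R'$ are given on a block by the two-row class. There the column exchange becomes a product of disjoint exchanges, at $j$ and its translates. Only finitely many of them matter.

By periodicity, $E$ is the product of the corresponding two-row matrices $E$ and a factor from the remaining rows. That factor is constant on the block and is the same for $\bar E$. Each two-row matrix $E$ depends only on its own pair of columns. So (11) follows by applying the two-row identity to these exchanges one at a time, with independent Kähler parameters, and then specializing to (5). ∎

**Proposition 5.3.** *The matrices $S$ satisfy (C1) and (C2) for every finite or periodic class.*

*Proof.* We use (C1) and (C2) only for the two-row classes formed by the probe and one other row. For finite $K$ these are thin, so Lemma 5.1 applies. Once the finite case is proved, it supplies the same input for periodic $K$. Thus one argument, run twice, covers both cases.

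*Proof of (C2).* Choose $c$ such that the exchange at gap $j$ fixes $\mathsf p^c$. This means $c\ne j,j+1$ in the finite case and $c\not\equiv j\pmod n$ in the periodic case. By Lemma 5.2, the matrices $U^{(k)}$ of $K^+$ satisfy
$$U^{(k+1)}=D'^{(k)}U^{(k)}(D^{(k)})^{-1}.$$
The probe does not contribute to $E$ on $K$. By Lemma 4.1 and (R3), $U^{(k_\pm)}|_K$ is the matrix $U$ of $K$ with shifted Kähler parameters, so it does not depend on $x$.

By Lemma 4.2, $U_{fg}\ne0$ forces $f$ and $g$ to agree at every such $c$. This says that they lie in one column block.

*Proof of (C1).* Let $P\subset K$ be a column block at gap $j$. Use the probe $\mathsf p^j$. Let $P^+\subset K^+$ be the column block containing $P$. It is convex for every $k$, so $B^{(k)}=S^{(k)}|_{P^+}$ is a sweep. Let $A^{(k)}$ be the matrix $S$ of the two-column class $P^+$, with the induced parameters.

On $P^+$, the probe row has exactly one 1 in columns $j,j+1$, and it is constant on every other translate of this pair. This has three consequences.

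* In the two-column class the other translates of the probe are constant rows. So step $k$ amounts to a single row exchange.
* The row blocks of step $k$ meet $P^+$ in $2\times2$ classes. These are the row blocks of the two-column class.
* The columns other than $j,j+1$ contribute a scalar to $D^{(k)}|_{P^+}$. Indeed, $u_{\mathsf p,k+1}$ is constant on $P^+$ at all gaps other than the translates of $j$. Moving an up column past a constant column does not change its factor.

By (R2), $A^{(k)}$ is therefore a sweep. Its diagonal blocks are those of the $2\times2$ classes, by (R1). The same holds for $B^{(k)}$, by (R1) followed by (C1) for two rows. The induced parameters are the same in both cases. So $Z^{(k)}=(A^{(k)})^{-1}B^{(k)}$ satisfies (8).

Let $A$ be the two-column matrix of $P$. At the ends, the probe lies above or below all other nonconstant rows of the two-column class. By (R3) and Lemma 4.1, $Z^{(k_\pm)}|_P$ equals $A^{-1}\cdot S|_P$ with shifted Kähler parameters. In both factors, $z_j-z_{j+1}$ is shifted by $\mp\eta$.

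Distinct elements of $P$ do not agree at $j$. By Lemma 4.2, the unitriangular matrix $A^{-1}\cdot S|_P$ is diagonal. Hence it is the identity. ∎

**Corollary 5.4.**

1. *For every finite two-row class, $S=\widetilde S$.*
2. *Suppose $f,g$ in such a class coincide outside an interval $J$ of columns. Delete any constant columns and any columns outside $J$, and shift $a_1-a_2$ so that the values of $u_{12}$ on $J$ are preserved. Then $S_{fg}$ is unchanged.*

*Proof.* Both $S$ and $\widetilde S$ satisfy (C1) and (C2), and they coincide for $2\times2$ classes. So they have the same matrices $U$. Hence a column exchange conjugates $S\widetilde S^{-1}$ by the diagonal matrix $E$. Reversing all the columns reverses the order on the class. So $S\widetilde S^{-1}$ is unitriangular for two opposite orders and equals the identity.

For part 2, pass to the mirror. Deleting a constant row does not change the variety. Deleting a common first or last row is governed by (R3), whose shift preserves the values of $\zeta_1$. So the entries before and after the deletion both equal the entry for the nonconstant columns of $J$ alone. The signs agree by Lemma 3.3(2). ∎

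## 6. Inserting a distant column

It remains to prove the mirror of (R3) for periodic arrays.

**Proposition 6.1.** *Let $K$ be a periodic class and $b\in\mathbb Z$. Let $\iota$ insert in column gap $l$, with a new Kähler parameter, the column whose entry in row $i$ is 1 exactly when $i>b$. Put*
$$\chi_i=\lceil (i-b)/m\rceil,\qquad \hat a_i=a_i\pm\eta\chi_i,$$
*with the sign $+$ for $l<0$ and $-$ for $l>0$. If $|l|$ is large, then for all $f,g\in K$,*
$$S_{\iota f,\iota g}=S_{fg}(\hat a,z,\eta).$$

*Proof.* Fix $c\in\{1,\dots,n\}$ and form $K^+$ with the probe $\mathsf p^c$. Extend the probe row to the new columns by copying the entries of row 0. This extends $\iota$ to an embedding of $K^+$ in a class $K^{++}$. Put $\hat x=x\pm\eta\chi_0$.

The classes $K^{++}$ for different $l$ are related by column exchanges. By Lemma 3.1, these preserve the ranks of all $N_{ii'}$. So we can choose $k_0$, independently of $l$, such that (R3) applies to $K^{++}$ at both ends. Fix such a $k_0$, large enough for $K^+$ as well. Then take $|l|$ large.

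*Convexity.* We claim that $\iota K^+$ is convex in $K^{++}$ for $|k|\le k_0$. The new column changes value at finitely many row gaps $i$, and these do not depend on $l$. For $|l|$ large, $H_{fg}(i,l)=0$ at these gaps for all $f,g\in K^+$.

Suppose $\iota g\le h\le\iota f$. Then $H_{\iota f,h}$ vanishes at these gaps on both sides of the new column. So $h-\iota f$ has sum zero on each maximal constant run of that column. As the entries are 0 or 1, $h$ has the same new column as $\iota f$. Thus $h\in\iota K^+$.

By Lemma 4.3, the restrictions $B^{(k)}$ to $\iota K^+$ of the matrices $S$ of $K^{++}$ form a sweep. We compare it with $A^{(k)}=S^{(k)}(\hat a,\hat x,z,\eta)$.

*Blocks.* Consider the probe row and row $k+1$, where $-k_0\le k<k_0$. There is a finite window of old columns outside which all old columns are constant on these two rows, for every element of $K^+$. Only a bounded set of translates of the new column, independent of $l$, is nonconstant on them. These translates lie to the left of the window if $l\ll0$, and to the right if $l\gg0$.

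Inside the window they add $\pm\eta(\chi_0-\chi_{k+1})$ to $u_{\mathsf p,k+1}$. This is exactly the effect of replacing $(a,x)$ by $(\hat a,\hat x)$. Their own factors in $D$ are constant on $K^+$. So the two sweeps have the same matrices $D$ up to scalars.

The parameters (5) of the old columns are the same in both. By (R1) and Corollary 5.4(2), the two sweeps have the same diagonal blocks. Hence $Z^{(k)}=(A^{(k)})^{-1}B^{(k)}$ satisfies (8), in the variables $\hat a,\hat x$.

*Ends.* Put
$$Z=S(\hat a,z,\eta)^{-1}\cdot(S_{\iota f,\iota g})_{f,g\in K}.$$
Apply (R3) to $K^+$ and to $K^{++}$. The differences of the old Kähler parameters are shifted equally in the two cases. By Lemma 4.1, $Z^{(k_\pm)}|_K$ is $Z$ with shifted Kähler parameters, so it does not depend on $x$.

By Lemma 4.2, $Z_{fg}=0$ unless $f$ and $g$ agree at $c$. Taking $|l|$ large enough for all $c=1,\dots,n$ gives $Z=1$. ∎

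## 7. Proofs of the main results

**Proof of Theorem 2.1, and hence of Theorem A.** Let $K$ be periodic. Fix $c$ and form $K^+$ with the probe $\mathsf p^c$. It has at least two rows per period, even when $m=1$. We compare $S^{(k)}$ with $\widetilde S^{(k)}$.

Apply Proposition 5.3 to the mirrors of the classes $K^+$. It shows that $\widetilde S^{(k)}$ satisfies (R1) and (R2), so it is a sweep. By Corollary 5.4(1), it has the same diagonal blocks as $S^{(k)}$. Hence $Z^{(k)}=(S^{(k)})^{-1}\widetilde S^{(k)}$ satisfies (8).

By (R3), $S^{(k_\pm)}|_K$ is $S$ with $z_j-z_{j+1}$ shifted by $\mp\eta$ for $j\equiv c\pmod n$. The mirror of inserting the probe is the insertion of Proposition 6.1, with $b=c$ and $l=k$. For $k_0$ large, that proposition shows that $\widetilde S^{(k_\pm)}|_K$ is $\widetilde S$ with the same shift. The sign is unchanged by Lemma 3.3(4), because $H_{fg}(k_\pm,c)=0$.

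By Lemma 4.1, $Z^{(k_\pm)}|_K$ is therefore $S^{-1}\widetilde S$ with shifted Kähler parameters. It does not depend on $x$. By Lemma 4.2, $(S^{-1}\widetilde S)_{fg}=0$ unless $f$ and $g$ agree at $c$. Since $c$ is arbitrary, $S^{-1}\widetilde S$ is diagonal. It is unitriangular, so $S=\widetilde S$. ∎

**Proof of Theorem B.** Take $m=n=1$. Then $X=\operatorname{Hilb}^d(\mathbb C^2)$, with $u=a_0-a_1$ and $\zeta=z_0-z_1$. For the standard polarization $c_1(T^{1/2})=c_1(V)+\text{const}$, so the Kähler parameter is $\zeta-\eta$.

Every row of an array encodes the same partition $\lambda$. Reflecting and complementing a row transposes its partition, so the mirror array encodes $\lambda^t$.

Write $\mathsf a$ and $\mathsf l$ for the arm and leg of a box. Pairs of a 0 and a 1 at distance $h$ to its right, in one row, correspond to boxes of hook length $h$. Each such pair contributes $h-1$ to $\operatorname{inv}$. So $\operatorname{inv}=\sum_\square(\mathsf a+\mathsf l)$. Also, $|H_{fg}|$ is the difference of the content sums $\sum_\square(\mathsf a-\mathsf l)$ of the two partitions. Hence $\varepsilon=1$, and Theorem 2.1 gives the claim. ∎

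**Instantons.** Take $(m,n)=(r,1)$ and $c_1=\dots=c_r$. Then $X$ is the moduli space of framed rank $r$ torsion-free sheaves on $\mathbb P^2$ with second Chern number $d$. The mirror of the array with no boxes is a vacuum, and adding a box moves a 1 of the mirror row by $r$ places. So the mirror is the variety of the $r$-cycle with $v=(d,\dots,d)$ and one framing line. This is the equivariant Hilbert scheme that resolves $\operatorname{Sym}^d(\mathbb C^2/\mathbb Z_r)$.

**Corollary 7.1 (poles in the Kähler variables).** *For generic $\eta$, the function*
$$\vartheta(N^-_{f^!})(z,-\eta)\cdot\operatorname{Stab}(f)|_g$$
*is entire in $(a,z)$. For the Hilbert scheme, with $V|_\lambda$ proportional to $\sum_{(r,s)\in\lambda} e^{(s-r)u-(r+s)\eta}$, the poles of $\operatorname{Stab}(\lambda)$ in $\zeta$ are bounded by the hook product*
$$\prod_{\square\in\lambda}\vartheta\big((\mathsf a+\mathsf l+1)\zeta+(\mathsf l-\mathsf a-1)\eta\big).$$

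*Proof.* The polar divisor of this function does not depend on $a$. By Theorem 2.1 the function equals $\pm\vartheta(N_g^-)\cdot\operatorname{Stab}(g^!)|_{f^!}(z,a,-\eta)$, whose polar divisor does not depend on $z$. So the divisor is empty for generic $\eta$.

For the Hilbert scheme, the weights of $N_\lambda^-$ are $(\mathsf a+\mathsf l+1)u+(\mathsf l+1-\mathsf a)\eta$. Transposing $\lambda$ and substituting $(\zeta,-\eta)$ gives the product. ∎
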